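\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}\numberwithin{lemma}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FX}{\mathcal{F}(X)}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\Sha}{\operatorname{Sha}}

\begin{document}

\title[Elliptic curves without low-lying zeroes]{Elliptic curves without low-lying zeroes and the size of the Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann Hypothesis for the L-functions of elliptic curves, we prove that a positive proportion of all elliptic curves over $\QQ$ of height at most $X$ have no zero within $c/\log X$ of the central point. This is predicted by the even orthogonal part of the symmetry type of the family, and the one-level density cannot detect it unless the Fourier support goes beyond $[-1,1]$. The curves that we obtain have rank zero, central value $(\log X)^{-1/2+o(1)}$, and Tate--Shafarevich group of analytic order $X^{1/12}(\log X)^{-1/2+o(1)}$. More precisely, every interval in the Keating--Snaith law for this family receives a positive proportion of the curves. We also prove a Gaussian upper bound for this law unconditionally. No hypothesis is made on the distribution of the root numbers.
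\end{abstract}

\maketitle

\section{Introduction}

According to Katz and Sarnak \cite{KaSa}, the zeroes near the central point in a family of L-functions are distributed like the eigenvalues near $1$ in a classical compact group. For elliptic curves this group should be the full orthogonal group. Its odd component accounts for the curves with a central zero forced by the functional equation. Its even component should account for curves whose lowest zero stays away from the central point, on the scale of the mean spacing. The purpose of this paper is to show that curves of the second kind make up a positive proportion of the family.

Every elliptic curve over $\QQ$ has a unique model
$$E_{a,b}: y^2=x^3+ax+b$$
in which $(a,b)\in\ZZ^2$ is \emph{minimal}, meaning that no prime $p$ has $p^4\mid a$ and $p^6\mid b$. Let $\FX$ be the set of curves whose height $\max(|a|^3,b^2)$ is at most $X$, so that $|\FX|\sim 4X^{5/6}/\zeta(10)$. We normalise $L(s,E)$ to have central point $1/2$. By GRH we mean the Riemann Hypothesis for these L-functions only. We then write $\gamma_1(E)\geq0$ for the least ordinate of a zero, so $\gamma_1(E)=0$ exactly when $L(1/2,E)=0$. The mean spacing of the low zeroes has order $1/\log X$.

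The usual tool for studying these zeroes is the one-level density. Young \cite{Y1} showed under the Generalized Riemann Hypothesis that it agrees with the orthogonal density $1+\frac12\delta_0$ for test functions with Fourier support in $(-7/9,7/9)$. Baier and Zhao \cite{BZ} obtained the range $(-7/10,7/10)$ without any hypothesis on Dirichlet L-functions. David, Huynh and Parks \cite{DHP} derived the density for all test functions, with lower order terms, from the ratios conjectures and the equidistribution of the root numbers. As they stress, the three orthogonal symmetry types cannot be told apart with small support. In particular, the known density theorems allow almost every curve to have a zero at distance $o(1/\log X)$ from $1/2$.

The same difficulty appears for the central values. Put
$$\nu_X(E)=\frac{\log L(1/2,E)+\frac12\log\log X}{\sqrt{\log\log X}},$$
with $\nu_X(E)=-\infty$ if $L(1/2,E)=0$. The model of Keating and Snaith \cite{KeSn} predicts that $\nu_X(E)$ is asymptotically a standard Gaussian on the curves with root number $+1$. For the quadratic twists of a fixed curve, Radziwi\l\l\ and Soundararajan proved the upper bound in this law \cite{RS1}, and a conditional lower bound \cite{RS2}. In those families the root number is a Dirichlet character. In the family of all curves it involves the M\"obius function of $4a^3+27b^2$, and its equidistribution is open. Young \cite{Y2} studied the central values in this family under the Generalized Riemann Hypothesis, and his non-vanishing theorem requires a further conjecture on the root numbers. Bhargava and Shankar \cite{BS} proved by algebraic methods that $L(1/2,E)\neq0$ for a positive proportion of curves. Their argument allows these values to be as small as $X^{-1/12}$, and the corresponding Tate--Shafarevich groups to be trivial.

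Our main result is Theorem \ref{main}. It states that under GRH, for every open interval $I$ there is a $c>0$ such that
\begin{equation}\label{intro}
\#\Big\{E\in\FX:\ \gamma_1(E)\geq \frac{c}{\log X},\ \ \nu_X(E)\in I\Big\}\geq c\,|\FX|
\end{equation}
for all large $X$. Theorem \ref{upper} gives an unconditional Gaussian upper bound for $\nu_X(E)$. In Corollary \ref{sha} we combine these with the Birch and Swinnerton-Dyer formula in rank zero \cite{OAI}. We find that, under GRH, a positive proportion of all elliptic curves have rank zero and
$$|\Sha(E)|=X^{1/12}(\log X)^{-1/2+o(1)}.$$
These curves therefore satisfy the analogue of the Brauer--Siegel theorem considered by Hindry \cite{Hi}, with the whole contribution coming from $\Sha(E)$.

We begin in Section \ref{averages} by averaging the Dirichlet coefficients over the family, in absolute value and slightly beyond the length $X^{2/3}$. This allows an approximate functional equation whose principal sum can be evaluated, and whose dual sum is short enough to be estimated in mean square. The root number occurs only in the dual sum. In Section \ref{moment} we twist the whole family by a bounded number of primes $d$. The resulting dual sums are the inner products of one unknown vector, formed by the root numbers, with almost orthogonal vectors, so most of them are small. This gives a mollified first moment, unconditionally. The main theorems are deduced in Section \ref{proofs}, and Section \ref{explanation} compares them with what the one-level density can give.

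\section{Averages over the family of all elliptic curves}\label{averages}

Let $A=X^{1/3}$, $B=X^{1/2}$, $\Delta=4a^3+27b^2$ and $e(x)=e^{2\pi ix}$. The value of $\eps>0$ may change from line to line, and ``negligible'' means $O(X^{-100})$. For any $(a,b)\in\ZZ^2$ and any prime $p\geq5$, put
$$\lambda(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\Big(\frac{x^3+ax+b}{p}\Big),\qquad \psi(p)=1_{p\nmid\Delta},$$
and define $\lambda(n)$ by
$$\sum_n\frac{\lambda(n)}{n^s}=\prod_{p\geq5}\Big(1-\frac{\lambda(p)}{p^s}+\frac{\psi(p)}{p^{2s}}\Big)^{-1}.$$
As a function of $(a,b)$, $\lambda(n)$ is periodic modulo the radical of $n$ and is bounded by the divisor function. If $\Delta\ne0$, this product is $L(s,E_{a,b})$ with the Euler factors removed at $2$, at $3$, and at the primes where $(a,b)$ is not minimal.

We write $\EE$ for the mean when $(a,b)$ is chosen uniformly and independently modulo each prime. Let $u$ be a non-residue modulo $p$. The substitution $(a,b)\mapsto(u^2a,u^3b)$ preserves $\psi(p)$ and changes the sign of $\lambda(p)$. Also,
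\begin{equation}\label{bmean}
\frac1p\sum_{b\bmod p}\lambda(p)^2=\frac1p\,\#\{x,x'\bmod p:\ x^3+ax\equiv x'^3+ax'\}-1,
\end{equation}
which is $1+O(1/p)$ when $p\nmid a$. Averaging \eqref{bmean} over $a$, we get
\begin{equation}\label{local}
\EE\lambda(p)^2=\EE\psi(p)=1-\frac1p,\qquad \EE\lambda(p)=\EE\lambda(p^2)=\EE\lambda(p^3)=0.
\end{equation}

Fix a smooth compactly supported function $w\geq0$ on $\RR^2$ with $\int w=1$, and let
$$\EE_X[g]=\frac1{AB}\sum_{a,b\in\ZZ}w\Big(\frac aA,\frac bB\Big)g(a,b).$$
Implied constants may depend on $w$. We call a function of $(a,b)$ \emph{short} if it has the form $\sum_ic_ig_i$, where $\sum|c_i|\leq X^{1/1000}$, $|g_i|\leq1$, and each $g_i$ is periodic modulo a squarefree number at most $X^{1/1000}$.

\begin{theorem}\label{level}
For every short function $g$,
$$\sum_{mn\leq X^{27/40}}\frac{\big|\EE_X[g\lambda(m)\lambda(n)]-\EE[g\lambda(m)\lambda(n)]\big|}{\sqrt{mn}}\ll X^{-1/125}.$$
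\end{theorem}

All that matters for us is that $27/40>2/3$. The proof starts with Poisson summation and reciprocity, as in \cite{Y1,Y2,BZ}, and continues with Gallagher's approach to the large sieve \cite{Ga}. We need two lemmata.

\begin{lemma}\label{cubes}
Let $j$ be a positive integer and $H,Y\geq1$. The number of pairs of integers $|h|,|h'|\leq H$ with $j\mid h^3-h'^3$ and $|h^3-h'^3|\leq Y$ is $\ll(jH)^\eps\big(H+(Y/j)^{2/3}\big)$.
\end{lemma}

\begin{proof}
There are $O(H)$ pairs with $h=h'$. Otherwise write $h=tu$, $h'=tu'$ with $(u,u')=1$, and put $j_t=j/(j,t^3)$ and $Y_t=Y/t^3\geq1$. Then $j_t\mid u^3-u'^3$, so $u$ and $u'$ are prime to $j_t$. Given $u$, the integer $u'$ lies in $O(j^\eps)$ classes modulo $j_t$, and in an interval of length $\ll Y_t/\max(|u|,Y_t^{1/3})^2$. Summing over $u$ and $t$ gives
$$\ll j^\eps\sum_{t\leq H}\Big(\frac Ht+\frac{Y^{2/3}(j,t^3)}{jt^2}\Big).$$
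For each $i\mid j$, the integers $t$ with $i\mid t^3$ are the multiples of a number at least $i^{1/3}$. Hence $\sum_t(j,t^3)t^{-2}\ll j^{1/3+\eps}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{meansquare}
Let $\ell$ be a squarefree multiple of $6$, and let $g$ be periodic modulo $\ell$ with $|g|\leq1$. If $R\geq1$ and $P=R\ell\leq X$, then
$$\sum_{\substack{R<r\leq2R\\ (r,\ell)=1}}\mu^2(r)\,\big|\EE_X[g\lambda(r)]\big|^2\ll X^\eps\Big(\frac{P^{2/3}}B+\frac{P^{11/3}\ell^2}{B^5}\Big).$$
\end{lemma}

\begin{proof}
Summing first over $b$ and then over $a$, we find that
$$\frac1{p^2}\sum_{a,b\bmod p}\lambda(p)\,e\Big(-\frac{ha+kb}p\Big)=\frac{\epsilon_p}p\Big(\frac kp\Big)e\Big(\frac{h^3\bar k^2}p\Big),$$
where $|\epsilon_p|=1$, and the right side is zero if $p\mid k$. Write $g=\sum_{h,k\bmod\ell}\hat g(h,k)e((ha+kb)/\ell)$, so that $\sum|\hat g|^2\leq1$, and let $\hat w(x,y)=\int w(u,v)e(ux+vy)\,du\,dv$. Poisson summation and the Chinese remainder theorem give
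$$\big|\EE_X[g\lambda(r)]\big|=\frac1r\bigg|\sum_{h,k\in\ZZ}\hat w\Big(\frac{hA}{r\ell},\frac{kB}{r\ell}\Big)\hat g(h\bar r,k\bar r)\Big(\frac kr\Big)e\Big(\frac{h^3\overline{k^2\ell}}r\Big)\bigg|.$$
Since $r>1$, we have $k\neq0$. With negligible error we may assume that $|h|\leq H=X^\eps P/A$ and $|k|\leq K=X^\eps P/B$, and in particular that $K\geq1$. It suffices to treat a dyadic range $K_0\leq|k|<2K_0$ with $K_0\leq K$. By additive reciprocity, the corresponding part of the double sum is $\Phi(r,r)$, where $\Phi=\sum_kf_k$ and
$$f_k(r,\rho)=1_{(r,k\ell)=1}\Big(\frac kr\Big)\sum_{|h|\leq H}\hat w\Big(\frac{hA}{\rho\ell},\frac{kB}{\rho\ell}\Big)\hat g(h\bar r,k\bar r)\,e\Big(\frac{h^3}{k^2\ell\rho}-\frac{h^3\bar r}{k^2\ell}\Big).$$
We extend $f_k$ to all $r\in\ZZ$ with period $4k^2\ell$, and write $\langle\cdot\rangle$ for the mean value of a periodic function of $r$.

We first separate $r$ from $\rho$. Since $A^3=B^2$, we have $|h|^3/(k^2\ell R)\leq X^\eps(K/K_0)^2$. Let $\delta=\frac14RX^{-\eps}(K_0/K)^2$. Then $\delta\,\partial_\rho\Phi$ has the same form as $\Phi$, with $\hat w$ replaced by other amplitudes. In both cases the $i$-th derivative of the amplitude in $\rho$ is $O_i(R^{-i})$ for $\rho\asymp R$, and this is all that we will use about it. We have
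\begin{equation}\label{sobolev}
|\Phi(r,r)|^2\ll\frac1\delta\int_{|\rho-r|\leq\delta}\big(|\Phi(r,\rho)|^2+|\delta\,\partial_\rho\Phi(r,\rho)|^2\big)d\rho,
\end{equation}
and we write only the first term from now on. Each $f_k\bar f_{k'}$ has period at most $M=\delta+64K_0^4\ell$. Choose a Schwartz function $\varphi\geq1_{[-1,1]}$ whose Fourier transform is supported in $[-\frac12,\frac12]$. By Poisson summation,
$$\sum_{|r-\rho|\leq\delta}|\Phi(r,\rho)|^2\leq\sum_{r\in\ZZ}\varphi\Big(\frac{r-\rho}M\Big)|\Phi(r,\rho)|^2=M\hat\varphi(0)\sum_{k,k'}\langle f_k\bar f_{k'}\rangle.$$

Suppose that some prime $p\nmid\ell k'$ divides $k$ exactly once. Then each term of $\langle f_k\bar f_{k'}\rangle$ has a factor $\sum_{r\bmod p^2}(\frac rp)e(uh^3\bar r/p^2)$ with $p\nmid u$. This vanishes, because $h^3$ is not exactly divisible by $p$. We call $k$ and $k'$ \emph{linked} if there is no such prime for either $(k,k')$ or $(k',k)$. Let $\Omega\geq0$ be a smooth function supported in $[\frac12,3]$ and equal to $1$ on $[\frac34,\frac94]$. Since $RM/\delta\ll X^\eps(R+K^4\ell)$, summing \eqref{sobolev} over $r$ gives
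\begin{equation}\label{linked}
\sum_{R<r\leq2R}|\Phi(r,r)|^2\ll X^\eps(R+K^4\ell)\sum_{k,k'\text{ linked}}(I_kI_{k'})^{1/2},
\end{equation}
where $I_k=R^{-1}\int\Omega(\rho/R)\langle|f_k|^2\rangle\,d\rho$.

We expand $I_k$ as a sum over $h,h'$. The integral over $\rho$ is negligible unless $|h^3-h'^3|\leq X^\eps k^2P$. On any reduced class modulo $\ell$, the mean of $1_{(r,k)=1}e(c\bar r/k^2\ell)$ has modulus at most $(c,k^2)/k^2$. Indeed, at a prime $p\nmid\ell$ we get a Ramanujan sum, and at a prime $p\mid\ell$ the mean vanishes unless $v_p(c)\geq v_p(k^2)$. Moreover, $r\mapsto k\bar r$ takes each value modulo $\ell$ at most $(k,\ell)$ times, so
$$\frac1\ell\sum_{\substack{r\bmod\ell\\(r,\ell)=1}}|\hat g(h\bar r,k\bar r)\hat g(h'\bar r,k\bar r)|\leq\frac{(k,\ell)}\ell.$$
Lemma \ref{cubes} now gives
$$I_k\ll X^\eps\frac{(k,\ell)}\ell\sum_{j\mid k^2}\frac j{k^2}\Big(H+\Big(\frac{k^2P}j\Big)^{2/3}\Big)\ll X^\eps\frac{(k,\ell)}\ell P^{2/3},$$
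where we used $P\leq X$ to bound $H$.

It remains to count the linked pairs. Write $|k|=k_1k_2$, where $k_1$ is the product of the primes $p\nmid\ell$ dividing $k$ exactly once. Then $k_2$ is a powerful number times a divisor of $\ell$, and the sum of $(k_2,\ell)^{1/2}$ over such $k_2\leq x$ is $\ll x^{1/2}\ell^\eps$. Let $u=(k_1,k_1')$. For a linked pair we have $k_1/u\mid k_2'$ and $k_1'/u\mid k_2$, so $u,k_2,k_2'$ determine $O(X^\eps)$ pairs. As $k_2,k_2'\leq2K_0/u$,
$$\sum_{k,k'\text{ linked}}(k,\ell)^{1/2}(k',\ell)^{1/2}\ll X^\eps\sum_{u\leq2K_0}\frac{K_0}u\ll X^\eps K.$$
Thus \eqref{linked} is $\ll X^\eps(R+K^4\ell)KP^{2/3}/\ell$. Dividing by $R^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Let $Y=X^{27/40}$. It suffices to prove the bound $\ell_0^3X^{-1/80+\eps}$ when $|g|\leq1$ and $g$ has squarefree period $\ell_0$, with $6\mid\ell_0$ and $\ell_0\leq6X^{1/1000}$. Write $mn=rs$, where $r$ is the product of the primes $p\nmid\ell_0$ dividing $mn$ exactly once. Then $g\lambda(m)\lambda(n)=g'\lambda(r)$, where $g'=g\lambda(s_1)\lambda(s_2)$ and $s_1s_2=s$. The function $g'$ is $O(X^\eps)$, and it has period $\ell=\operatorname{rad}(\ell_0s)\leq\ell_0s^{1/2}$. Each triple $(r,s_1,s_2)$ comes from $O(X^\eps)$ pairs $(m,n)$, and the sum of $s^{-1/2}$ over all possible $(s_1,s_2)$ is $O(X^\eps)$.

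If $r>1$, then $\EE[g'\lambda(r)]=0$. We apply Cauchy's inequality and Lemma \ref{meansquare} in dyadic ranges of $r$, with $P\leq Y\ell_0s^{-1/2}$. These terms contribute
$$\ll X^\eps\ell_0^3\big(Y^{1/3}B^{-1/2}+Y^{11/6}B^{-5/2}\big)\ll\ell_0^3X^{-1/80+\eps}.$$

If $r=1$, we apply Poisson summation to $g'$. The zero frequency gives $\EE[g']$, and the frequencies with $k\neq0$ are negligible since $\ell\ll X^{0.34}$. Let $\ell_2$ be the product of the primes $p\nmid\ell_0$ with $p^2\,\|\,s$. The factor of $g'$ at such a prime is $\lambda(p)^2$ or $\lambda(p)^2-\psi(p)$. By \eqref{bmean}, its mean over $b$ is a constant plus $O(1/p)$ for every $a\not\equiv0$. Hence $\hat g'(h,0)\ll X^\eps(h,\ell_2)/\ell_2$. The frequencies $0<|h|\leq X^\eps\ell/A$ therefore contribute
$$\ll\frac{X^\eps\ell}{A\ell_2}\leq\frac{X^\eps\ell_0Y^{1/3}}A\ll\ell_0X^{-1/10}.$$
Summing over $s_1,s_2$ completes the proof.
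\end{proof}

We will also use the following standard estimate, to compare conductors with discriminants.

\begin{lemma}\label{squares}
Let $T\geq1$. The number of pairs $a\ll A$, $b\ll B$ such that $\Delta\neq0$ and $p^2\mid\Delta$ for some prime $p>T$ is $\ll AB(T^{-1}+X^{-1/11})$.
\end{lemma}

\begin{proof}
We may assume that $T\geq3$ and $a\neq0$. Given $a$ and $p$, the integer $b$ lies in at most $2(a,p)$ classes modulo $p^2$. So the primes $T<p\leq X^{2/5}$ contribute $\ll\sum_pA(B/p^2+1)$, which is acceptable. If $p>X^{2/5}$, then $\Delta=up^2$ with $0<|u|\ll X^{1/5}$. For fixed $a$ and $u$, the equation $(up)^2-27ub^2=4ua^3$ has $O(X^\eps)$ solutions of size $X^{O(1)}$, by the divisor bound in $\QQ(\sqrt{3u})$. These primes contribute $O(AX^{1/5+\eps})$.
\end{proof}

\section{A mollified first moment in twisted families}\label{moment}

Let $\cD$ be either $\{1\}$ or the set of primes $d\equiv1\bmod4$ in $(D,2D]$, where $D$ is a large constant. For $d\in\cD$ put $\chi_d=(\frac\cdot d)$, with $\chi_1$ identically $1$, and
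$$L_{a,b}(s,d)=\sum_n\frac{\lambda(n)\chi_d(n)}{n^s}=\prod_{p\geq5}L_p(s,d).$$
We also fix a real polynomial $Q$, and a constant $\theta>0$ which is small in terms of $Q$. Throughout, $X$ is large in terms of $Q$, $\theta$ and $D$. In this section the implied constants never depend on $D$, and $C$ denotes an absolute constant.

Our mollifier is of the type introduced by Radziwi\l\l\ and Soundararajan \cite{RS1}; see also \cite{Ha,LR}. Let $y=X^\theta$, $\theta_j=\theta e^{-j}$ and $k_j=2\lceil\theta_j^{-1/2}\rceil$, and let $J$ be the least integer with $\theta_J\leq(\log\log X)^{-4}$. For $0\leq j<J$, let $\mathcal I_j$ be the set of primes in $(X^{\theta_{j+1}},X^{\theta_j}]$. Let $\mathcal I_J$ be the set of primes in $[5,X^{\theta_J}]$ which are not in $\cD$, and put $\mathcal I=\bigcup_j\mathcal I_j$. With $e_k(x)=\sum_{i\leq k}x^i/i!$, define
$$P_{j,d}=\sum_{p\in\mathcal I_j}\log L_p(\tfrac12,d),\qquad Z_d=\prod_{j=0}^Je^{P_{j,d}},\qquad W_d=\prod_{j=0}^Je_{k_j}(-P_{j,d}).$$
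Since the $k_j$ are even, $W_d>0$. Put $\eta(n)=n^{-1/\log y}\max(0,1-\log n/\log y)$, so that $|\eta(n)-1|\leq2\log n/\log y$. Finally, let
$$\cN_d=\frac{\log Z_d+\frac12\log\log X}{\sqrt{\log\log X}},\qquad R_d=\sum_{p\in\mathcal I}\frac{\lambda(p)\chi_d(p)}{\sqrt p}(\eta(p)-1),$$
$$U_d=\theta R_d^2+\sum_{j=0}^J\Big(\frac{10P_{j,d}}{k_j}\Big)^2,\qquad G_d=W_d\big(Q(\cN_d)-U_d\big).$$
The term $U_d$ makes the weight $G_d$ negative whenever one of these sums over primes is abnormally large. This will spare us from bounding a second moment of the central values.

As $\sum_j\theta_jk_j\ll\theta^{1/2}$, expanding the polynomials shows that $U_d$, $W_d$ and $G_d$ are short once $\theta$ is small. So are their products in pairs, even after multiplication by a bounded function of period $dd'$ with $d,d'\in\cD$, or of period $d$. In the averages below, L-values are taken to be zero when $\Delta=0$.

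\begin{theorem}\label{firstmoment}
If $\cD=\{1\}$, then $\EE_X[L_{a,b}(\frac12,1)W_1]\ll_\theta1$. In the other case,
$$\frac1{|\cD|}\sum_{d\in\cD}\Big|\EE_X\big[1_{(d,\Delta)=1}L_{a,b}(\tfrac12,d)\,G_d\big]-\EE[Z_dG_d]\Big|\ll_{\theta,Q}(\log D)^{-1/2}.$$
\end{theorem}

We first study the mollifier with respect to $\EE$, whose $L^q$-norms we denote by $\|\cdot\|_q$. For real $x$,
\begin{equation}\label{taylor}
|e^xe_k(-x)-1|\leq e^{|x|}\sum_{i>k}\frac{|x|^i}{i!}\leq3^{-k}e^{4|x|}.
\end{equation}
The right side is at most $2^{-k}$ when $|x|\leq k/10$. Therefore
\begin{equation}\label{good}
U_d<1\quad\Longrightarrow\quad\tfrac12\leq Z_dW_d\leq2\quad\text{and}\quad|R_d|\leq\theta^{-1/2}.
\end{equation}

\begin{lemma}\label{model}
We have $\|Z_dW_d-1\|_8\ll\theta$, $\|U_d\|_8\ll\theta$, and
\begin{equation}\label{mainterm}
\EE[Z_dG_d]=\frac1{\sqrt{2\pi}}\int_\RR Q(x)e^{-x^2/2}dx+O_Q(\theta).
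\end{equation}
If $\RRe z=2/\log X$, then
\begin{equation}\label{ltwo}
\|L_{a,b}(\tfrac12+z,d)\,G_d\|_2\ll_{\theta,Q}(1+|z|\log X)^C.
\end{equation}
The last bound also holds with $W_d$ in place of $G_d$, and with any of the Euler factors at primes of $\cD$ removed.
\end{lemma}

\begin{proof}
For $p\neq d$ and $\RRe z\geq0$,
\begin{equation}\label{logfactor}
\log L_p(\tfrac12+z,d)=\frac{\chi_d(p)\lambda(p)}{p^{1/2+z}}+\frac{\lambda(p)^2-2\psi(p)}{2p^{1+2z}}+O(p^{-3/2}).
\end{equation}
These variables are independent as $p$ varies. At $z=0$ they have mean $-1/2p+O(p^{-3/2})$ and variance $1/p+O(p^{-3/2})$, by \eqref{local}. Hence the moments of $\cN_d$ tend to those of the standard Gaussian.

Let $\sigma_j=\sum_{p\in\mathcal I_j}1/p$. Then $\sigma_j\leq2$ for $j<J$, while $\sigma_J\ll\log\log X$ and $k_J\geq(\log\log X)^2$. We have $\|P_{j,d}\|_{16}\ll1+\sigma_j$ and $\|R_d\|_{16}\ll1$, which gives the bound for $U_d$. We also have $\EE e^{\pm32P_{j,d}}\leq e^{C\sigma_j}$. By \eqref{taylor} and independence,
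$$\|Z_dW_d-1\|_8\leq\prod_j\big(1+2\cdot3^{-k_j}e^{C\sigma_j}\big)-1\ll\theta.$$
Now \eqref{mainterm} follows from H\"older's inequality.

For $\RRe z>0$, \eqref{local} shows that the Dirichlet series and the Euler product of $L_{a,b}(\frac12+z,d)$ converge in $L^2$, and that $\EE|L_p(\frac12+z,d)|^2=1+O(p^{-1-2\RRe z})$. So the primes outside $\mathcal I$ contribute a factor $O_\theta(1)$ to \eqref{ltwo}. By \eqref{logfactor},
\begin{align*}
\EE\prod_{p\in\mathcal I}\bigg|\frac{L_p(\frac12+z,d)}{L_p(\frac12,d)}\bigg|^4&\ll\prod_{p\leq y}\Big(1+\frac{C\min(1,|z|\log p)}p\Big)\\
&\ll(1+|z|\log X)^C.
\end{align*}
Since $\|Z_dW_d\|_8$ and $\|Q(\cN_d)-U_d\|_8$ are bounded, H\"older's inequality gives \eqref{ltwo}.
\end{proof}

The next lemma records how the functional equation depends on $d$.

\begin{lemma}\label{fe}
Let $0<|\Delta|\ll X$ and $(d,\Delta)=1$. For $\sigma=\RRe s\geq0$ we have
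$$L_{a,b}(\tfrac12-s,d)=\chi_d(\Delta)\,d^{2s}\,\xi_d(s)\,L_{a,b}(\tfrac12+s,d),$$
where $\xi_d(s)=\xi_d(s;a,b)$ is holomorphic and $\xi_d(s)\ll X^\sigma(1+|s|)^{2\sigma}$, uniformly for bounded $\sigma$. Furthermore, $\xi_d$ depends on $d$ only through the values $\chi_d(p)$ at the primes with $p\leq3$ or $p^2\mid\Delta$.
\end{lemma}

\begin{proof}
Let $E=E_{a,b}$ have conductor $N$ and root number $\omega_E$. The number $q=16|\Delta|/N$ is an integer, and a prime $p\geq5$ can divide it only if $p^2\mid\Delta$. The twist $E^{(d)}$ has conductor $Nd^2$ and root number $\omega_E\chi_d(-N)=\omega_E\chi_d(q)\chi_d(\Delta)$.

Let $S$ consist of $2$, $3$ and the primes at which $(a,b)$ is not minimal. Those other than $2$ and $3$ satisfy $p^{12}\mid q$, so $N\prod_{p\in S}p^2\ll X$. By modularity \cite{BCDT}, the stated identity holds with
$$\xi_d(s)=\omega_E\chi_d(q)\frac{\Gamma(1+s)}{\Gamma(1-s)}\Big(\frac N{4\pi^2}\Big)^s\prod_{p\in S}\prod_\beta\frac{1-\chi_d(p)\beta p^{-1/2+s}}{1-\chi_d(p)\bar\beta p^{-1/2-s}}.$$
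Here $\beta$ runs over the two local roots of $E$ at $p$, which satisfy $|\beta|\leq1$. Each quotient has modulus at most $p^\sigma$, because $|1-xz|\leq|z-\bar x|$ when $|x|<1\leq|z|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{firstmoment}]
We use an unbalanced approximate functional equation, as in \cite{Y2}. Let $\phi_0,\phi_1\geq0$ be smooth functions of integral $1$, supported in $[0.674,0.675]$ and $[0.33,1/3]$ respectively. Put $\kappa_i(s)=\int\phi_i(t)X^{st}dt$ and
$$V_i(n)=\frac1{2\pi i}\int_{(2)}n^{-s}\kappa_i(s)\frac{ds}s=\int_{X^t>n}\phi_i(t)\,dt.$$
For $\sigma\geq0$ and any $K$, we have $\kappa_0(-s)\ll X^{-0.674\sigma}(1+|s|\log X)^{-K}$. Cauchy's theorem gives
\begin{equation}\label{afe}
L_{a,b}(\tfrac12,d)=\sum_n\frac{\lambda(n)\chi_d(n)V_0(n)}{\sqrt n}+\frac1{2\pi i}\int_{(2)}L_{a,b}(\tfrac12-s,d)\kappa_0(-s)\frac{ds}s.
\end{equation}
In the integral we apply Lemma \ref{fe}, expand the Dirichlet series, and write $1=V_1(n)+(1-V_1(n))$. The second part has $n>X^{0.33}$. Since $0.674+0.33>1$, moving the line far to the right shows that it is negligible. So the second term of \eqref{afe} may be replaced by the dual sum
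\begin{equation}\label{dual}
\frac1{2\pi i}\int_{(1/\log X)}d^{2s}\xi_d(s)\chi_d(\Delta)F_d(s)\kappa_0(-s)\frac{ds}s,
\end{equation}
where $F_d(s)=\sum_n\lambda(n)\chi_d(n)V_1(n)n^{-1/2-s}$.

We first consider the principal sum, which has length $X^{27/40}$. The function $g=1_{(d,\Delta)=1}G_d$ is short, so by Theorem \ref{level} this sum contributes
$$\sum_n\frac{\EE[g\lambda(n)]\chi_d(n)V_0(n)}{\sqrt n}+o(1).$$
If a component $g_i$ of $g$ has period $\ell$, then by \eqref{local} we have $\EE[g_i\lambda(n)]=0$ unless every prime $p\mid n$ satisfies $p\mid\ell$ or $p^4\mid n$. Hence $\sum_n|\EE[g_i\lambda(n)]|n^{-3/10}\ll X^\eps$, and we can remove $V_0$ with an error $o(1)$. The complete sum is
$$\EE[Z_dG_d]\;\EE[1_{(d,\Delta)=1}]\prod_{p\geq5,\ p\notin\mathcal I}\EE L_p(\tfrac12,d).$$
As $\EE L_p(\frac12,d)=1+O(p^{-2})$, this equals $\EE[Z_dG_d]+O_Q(1/D)$.

We now turn to the dual sum. Fix $s$ with $\RRe s=1/\log X$, and put $t=1+|s|\log X$ and
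$$u_d=\chi_d(\Delta)F_d(s)G_d.$$
We claim that
\begin{equation}\label{gram}
\EE_X|u_d|^2\ll t^{2C},\qquad\EE_X[u_d\bar u_{d'}]\ll t^{2C}/D\quad(d\neq d'),
\end{equation}
with constants depending on $\theta$ and $Q$. Since $F_d$ has length $X^{1/3}$, Theorem \ref{level} lets us replace $\EE_X$ by $\EE$, with an error $O(X^{-1/125})$ uniformly in $s$. In $L^2$ we have
$$F_d(s)=\frac1{2\pi i}\int_{(1/\log X)}L_{a,b}(\tfrac12+s+z,d)\kappa_1(z)\frac{dz}z,$$
and $\kappa_1(z)\ll(1+|z|\log X)^{-K}$ on this line. So the first bound follows from \eqref{ltwo}.

For the second bound, we use the same integral for $F_d$ and $F_{d'}$, and separate the Euler factors at $d$ and $d'$. These two primes do not occur in $G_d$ or $G_{d'}$. The sum of $\chi_d(\Delta)$ over $b\bmod d$ is $\chi_d(27)(d\,1_{d\mid a}-1)$, so $\EE\chi_d(\Delta)=0$. As the Euler factor at $d$ is $1+O(D^{-1/2})$, the prime $d$ contributes a factor $O(D^{-1/2})$. The same holds for $d'$. The remaining primes are handled by Cauchy's inequality and \eqref{ltwo}. This proves \eqref{gram}.

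Since $|\cD|\leq D$, the Gram matrix of the $u_d$ has operator norm $O(t^{2C})$. Thus
\begin{equation}\label{bessel}
\sum_{d\in\cD}\big|\EE_X[\xi u_d]\big|^2\ll t^{2C}\,\EE_X|\xi|^2
\end{equation}
for \emph{every} function $\xi$ of $(a,b)$.

Let $T=\frac12\log D$, and divide $\cD$ into at most $2^T$ classes according to the values $\chi_d(p)$ for $p\leq T$. Let $\mathcal G$ be the set of pairs $(a,b)$ such that $p^2\nmid\Delta$ for all $p>T$. By Lemma \ref{fe}, for each class there is one function $\xi\ll t$ such that $1_{\mathcal G}\xi_d(s)u_d=\xi u_d$ for all $d$ in that class. We apply \eqref{bessel} to each class. Outside $\mathcal G$ we use Cauchy's inequality, \eqref{gram} and Lemma \ref{squares}. The result is
\begin{align*}
\frac1{|\cD|}\sum_{d\in\cD}\big|\EE_X[\xi_d(s)u_d]\big|&\ll t^{C+1}\Big(\Big(\frac{2^T}{|\cD|}\Big)^{1/2}+T^{-1/2}\Big)\\
&\ll t^{C+1}(\log D)^{-1/2}.
\end{align*}
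Since $\int t^{C+1}|\kappa_0(-s)|\,|ds/s|\ll1$, inserting this in \eqref{dual} proves the second assertion.

For the first assertion we repeat the argument with $d=1$ and with $W_1$ in place of $G_d$. The $O(X^{1/6})$ pairs with $\Delta=0$ contribute $o(1)$ to the average of the principal sum, so this average is $\EE[Z_1W_1]+o(1)\ll1$. The dual sum contributes $O_\theta(1)$, by Cauchy's inequality and the first bound of \eqref{gram}.
\end{proof}

\section{Low-lying zeroes, central values and Tate--Shafarevich groups}\label{proofs}

\begin{theorem}\label{main}
Assume GRH. For every non-empty open interval $I\subset\RR$ there is a constant $c>0$ such that, for all large $X$, at least $c\,|\FX|$ curves $E\in\FX$ satisfy
$$\gamma_1(E)\geq\frac c{\log X}\qquad\text{and}\qquad\nu_X(E)\in I.$$
\end{theorem}

\begin{theorem}\label{upper}
Unconditionally, for every $V\in\RR$,
$$\limsup_{X\to\infty}\frac{\#\{E\in\FX:\nu_X(E)\geq V\}}{|\FX|}\leq\frac1{\sqrt{2\pi}}\int_V^\infty e^{-x^2/2}dx.$$
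\end{theorem}

Both proofs use the fact that $L(1/2,E)\geq0$ for every $E$ (see \cite{Guo}), which implies that $L_{a,b}(\frac12,d)\geq0$ for $(d,\Delta)=1$. The following lemma is the only place where GRH is needed.

\begin{lemma}\label{grh}
Assume GRH. Let $0<|\Delta|\ll X$ and $(d,\Delta)=1$, and let $E$ be the twist of $E_{a,b}$ by $d$. Then
$$L_{a,b}(\tfrac12,d)\ll_{\theta,D}\min\big(1,\gamma_1(E)\log X\big)\,Z_d\,e^{R_d}.$$
\end{lemma}

\begin{proof}
We may assume that $L(1/2,E)\neq0$. Let $\sigma=1/\log y$. The completed L-function satisfies $\Lambda(\frac12+\sigma)=\Lambda(\frac12)\prod_{\gamma>0}(1+\sigma^2/\gamma^2)$, and the conductor satisfies $N_E^\sigma\ll1$. Hence
$$L(\tfrac12,E)\ll\min\big(1,\gamma_1(E)\log X\big)L(\tfrac12+\sigma,E).$$
Let $\beta_p,\beta_p'$ be the local roots of $E$. We use Soundararajan's inequality \cite{So}, in the form obtained by Chandee \cite[proof of Theorem 2.1, with $\lambda=1$]{Ch}. It states that under GRH,
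$$\log L(\tfrac12+\sigma,E)\leq\sum_{p^k\leq y}\frac{\beta_p^k+\beta_p'^k}{kp^{k/2}}\eta(p^k)+O\Big(1+\frac{\log N_E}{\log y}\Big).$$
Since $|\eta(n)-1|\leq2\log n/\log y$, the right side equals
$$\sum_{p\leq y}\log L_p(\tfrac12,E)+\sum_{p\leq y}\frac{\beta_p+\beta_p'}{\sqrt p}(\eta(p)-1)+O(1).$$
To pass to $L_{a,b}(\frac12,d)$, we remove the Euler factors at the set $S$ in the proof of Lemma \ref{fe}. Those with $p\leq y$ cancel the corresponding terms of the first sum. Since $\sum_{p\in S}\log p\ll\log X$, the factors with $p>y$ contribute $O(1)$, and so do the terms $p\in S$ of the second sum. The primes of $\cD$ contribute $O_D(1)$. What remains is $\log Z_d+R_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\alpha<\beta$ with $[\alpha,\beta]\subset I$. Polynomials are dense in $L^2((1+x^2)e^{-x^2/2}dx)$. Taking a polynomial $q$ close to $1_{[\alpha,\beta]}$ in this space, we see that $(x-\alpha)(\beta-x)q(x)^2$ has positive Gaussian mean. After scaling, we obtain a polynomial $Q\leq1_{[\alpha,\beta]}$ with Gaussian mean $m>0$.

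Take $w$ supported in $[-1,1]^2$. By \eqref{mainterm}, we can fix $\theta$ so that $\EE[Z_dG_d]\geq3m/4$. By Theorem \ref{firstmoment}, we can then fix $D$ so that for every large $X$ some $d\in\cD$ satisfies
\begin{equation}\label{positive}
\EE_X\big[1_{(d,\Delta)=1}L_{a,b}(\tfrac12,d)G_d\big]\geq m/2.
\end{equation}
From now on, constants may depend on all these choices.

If $G_d>0$, then $\cN_d\in[\alpha,\beta]$, $U_d<1$ and $G_d\leq W_d$. In this case \eqref{good} and Lemma \ref{grh} give
\begin{equation}\label{bounded}
L_{a,b}(\tfrac12,d)G_d\leq\frac{2L_{a,b}(\frac12,d)}{Z_d}\ll\min\big(1,\gamma_1(E_{a,b}^{(d)})\log X\big).
\end{equation}
If $G_d\leq0$, then $L_{a,b}(\frac12,d)G_d\leq0$. So the function averaged in \eqref{positive} is bounded above by a constant, and it must be at least $m/4$ for $\gg AB$ pairs $(a,b)$. By \eqref{bounded}, these pairs satisfy
$$\gamma_1(E_{a,b}^{(d)})\gg\frac1{\log X},\qquad L_{a,b}(\tfrac12,d)\asymp Z_d,\qquad\cN_d\in[\alpha,\beta].$$

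The number of pairs with $u^4\mid a$ and $u^6\mid b$ for some $u>u_0$ is $\ll AB/u_0^9+B$. We discard them, taking $u_0$ to be a large constant. For the remaining pairs we have $L(\frac12,E_{a,b}^{(d)})\asymp L_{a,b}(\frac12,d)$, and each curve arises at most $u_0$ times. These curves have height at most $X'=(2D)^6X$, and $\nu_{X'}(E_{a,b}^{(d)})=\cN_d+o(1)$ lies in $I$. This proves the theorem for $X'$, which is an arbitrary large number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We follow the strategy of \cite{RS1}. Take $\cD=\{1\}$ and $w>0$ on $[-1,1]^2$. By Theorem \ref{firstmoment} and positivity, $L_{a,b}(\frac12,1)W_1\leq\log\log X$ for all but $o(AB)$ curves of $\FX$. By Theorem \ref{level} and Lemma \ref{model}, $\EE_X[U_1]\ll\theta$, so $U_1<1$ for all but $O(\theta AB)$ curves. For the other curves, \eqref{good} gives $L(\frac12,E)\ll Z_1\log\log X$. Theorem \ref{level} also gives
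$$\EE_X\Big|\sum_{j<J}P_{j,1}\Big|^2\ll J^2=o(\log\log X).$$
Therefore, outside a set of $O(\theta AB)+o(AB)$ curves,
$$\nu_X(E)\leq\frac{P_{J,1}+\frac12\log\log X}{\sqrt{\log\log X}}+o(1).$$

Fix $p_0$, and consider the pairs $|a|\leq A$, $|b|\leq B$ which are minimal at all $p\leq p_0$. Any fixed power of $P_{J,1}$ is a sum of $X^{o(1)}$ bounded functions of period $X^{o(1)}$. We can therefore compute its mean on this set by counting lattice points in residue classes, and the primes $p\leq p_0$ change $P_{J,1}$ only by $O(1)$. By \eqref{logfactor} and $\sigma_J=\log\log X+O(\log\log\log X)$, the moments of the last quotient tend to the Gaussian moments. The minimal pairs have relative density $1+O(p_0^{-9})$ in this set. Letting $X\to\infty$, then $p_0\to\infty$ and $\theta\to0$, completes the proof.
\end{proof}

If $L(1/2,E)\neq0$, then $E(\QQ)$ and $\Sha(E)$ are finite \cite{Ko}. The Birch and Swinnerton-Dyer formula for such a curve is
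\begin{equation}\label{bsd}
|\Sha(E)|=\frac{L(1/2,E)\,|E(\QQ)|^2}{\Omega_E\prod_pc_p},
\end{equation}
where $\Omega_E$ is the real volume and the $c_p$ are the Tamagawa numbers. It is proved for all these curves in the recent preprint \cite{OAI}, which we use only here. Independently of \cite{OAI}, the next result holds for the analytic order of $\Sha(E)$, that is, for the right side of \eqref{bsd}.

\begin{corollary}\label{sha}
For $E\in\FX$ with $L(1/2,E)\neq0$, put
$$\nu_X^*(E)=\frac{\log|\Sha(E)|-\frac1{12}\log X+\frac12\log\log X}{\sqrt{\log\log X}},$$
and put $\nu_X^*(E)=-\infty$ otherwise. Then Theorems \ref{main} and \ref{upper} hold with $\nu_X^*$ in place of $\nu_X$. In particular, under GRH a positive proportion of the curves in $\FX$ have rank zero and $|\Sha(E)|=X^{1/12}(\log X)^{-1/2+o(1)}$.
\end{corollary}

\begin{proof}
It suffices to show that for every $\delta>0$ we have $|E(\QQ)_{\rm tors}|^2/(\Omega_E\prod c_p)\asymp_\delta X^{1/12}$ outside a proportion $O(\delta)$ of $\FX$. The torsion is bounded, by Mazur's theorem. Outside a proportion $\delta$ we have $|\Delta|\gg_\delta X$, and rescaling the period integral then gives $\Omega_E\asymp_\delta X^{-1/12}$. We always have $c_p\leq\max(4,v_p(16\Delta))$, and $c_p=1$ if $p\geq5$ and $p^2\nmid\Delta$. By Lemma \ref{squares}, we may assume that $p^2\nmid\Delta$ for all $p>1/\delta$. For each of the finitely many other primes, the density of the pairs with $p^k\mid\Delta$ tends to zero as $k\to\infty$. So $\prod c_p\ll_\delta1$ outside a proportion $O(\delta)$.
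\end{proof}

\section{Comparison with the one-level density}\label{explanation}

We end by explaining why Theorem \ref{main} lies beyond the density theorems. If the one-level density is known for support $(-\sigma,\sigma)$, with $\sigma\leq1$, then under GRH it bounds the average number of zeroes within $o(1/\log X)$ of the central point by $\frac12+\frac1\sigma$. For $\sigma=7/9$ this is less than $2$, so a positive proportion of curves have at most one such zero. All of them could have odd sign, however.

Knowing that the signs are equidistributed would not help. If each odd curve had one such zero and each even curve had two, the average would be $3/2$, and to exclude this one needs $\sigma>1$. Young makes the same observation about rank zero in \cite{Y2}. The first moment of Section \ref{moment} avoids this barrier, because it uses the functional equation to replace the long sums by short ones weighted by the root number.

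Twisting has been used before to control root numbers. Wong \cite{Wo} and Bhargava and Shankar \cite{BS} pair a curve with its twist by $-1$ to produce both signs. Here we need more, namely that the sign is almost uncorrelated with a Dirichlet polynomial of length $X^{1/3}$. The inequality \eqref{bessel} provides this for most $d$. The mollifier lets us keep $d$ bounded, so that the twisted family still has positive density among all curves.

This also shows the limits of the method. The curves that we find have additive reduction at $d$, and their proportion is far below the conjectured $1/2$. We prove nothing about the equidistribution of the root numbers in $\FX$ itself. Finally, twisting does not preserve a rational point, so the method does not apply to families with a forced zero, such as the family of Washington studied in \cite{DHP}.

\end{document}
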